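\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\He}{\mathbb H}
\newcommand{\Hm}{\mathcal H}
\newcommand{\I}{\mathcal I}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spn}{\operatorname{span}}

\title{Vertical projections of unrectifiable sets\\ in the Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when the Besicovitch--Federer projection theorem holds for the
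vertical projections of the Heisenberg group $\He^n$. For sets of codimension
$k$, $1\le k\le n$, it is true if $k<n$ and false if $k=n$. In particular it
holds for hypersurfaces in every Heisenberg group except the first. In $\He^1$
we construct an Ahlfors regular, purely unrectifiable set which has big vertical
projections, at all places and scales, for a whole interval of directions.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Motivation and main results}

This article asks whether \emph{intrinsic rectifiability} in the Heisenberg
groups can be recognized from projections.

In Euclidean space the answer is the theorem of Besicovitch \cite{Be} and Federer
\cite{Fe}. A Borel set of finite $\Hm^m$ measure is purely $m$-unrectifiable if
and only if almost all of its orthogonal projections onto $m$-planes have measure
zero. No assumption on densities is needed.

Both sides of this equivalence have standard counterparts in $\He^n$. Fix
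$1\le k\le n$ and put $m=2n+2-k$. Following Franchi, Serapioni and Serra Cassano
\cite{FSSC1,FSSC2}, rectifiability in codimension $k$ is defined with the level
sets of maps $F\in C^1_H(\He^n,\R^k)$ whose horizontal differential is
surjective. These sets have Hausdorff dimension $m$. The orthogonal projections
are replaced by the \emph{vertical projections} $\Pi_V$, whose fibres are the left
cosets of a $k$-dimensional horizontal subgroup $V$. For $k=1$ the problem
therefore reads: must a purely unrectifiable set of finite $\Hm^{2n+1}$ measure
be missed by almost every horizontal line?

The Euclidean proof meets an obstacle here. It controls the mass of a set in a
cone by looking along the lines through the vertex. In $\He^n$ the horizontal
lines through a point fill only a hyperplane, and a set can avoid this hyperplane
while having much mass in every cone. To our knowledge the problem was open for
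all $n$ and $k$. Its solution is the following.

\begin{theorem}\label{t:main}
Let $1\le k\le n$ and $m=2n+2-k$.
\begin{enumerate}
\item\label{i:true} If $k<n$, a Borel set $E\subset\He^n$ with $\Hm^m(E)<\infty$
is purely unrectifiable if and only if $|\Pi_V(E)|=0$ for almost every
$k$-dimensional horizontal subgroup $V$ (Proposition~\ref{p:easy},
Theorem~\ref{t:regular}).
\item\label{i:false} If $k=n$, there is a compact, $m$-Ahlfors regular, purely
unrectifiable set $E\subset\He^n$ such that $|\Pi_V(E)|>0$ for almost every $V$
(Theorem~\ref{t:irregular}).
\item\label{i:big} For $n=1$, let $\Pi_\theta$ be the projection along the
direction $(\cos\theta,\sin\theta)$. The set in item~\ref{i:false} satisfies
\[
 |\Pi_\theta(E\cap B(p,r))|\ge r^3/C
 \qquad(p\in E,\quad 0<r\le1,\quad|\theta|\le\pi/3)
\]
with an absolute constant $C$ (Proposition~\ref{p:E}).
\item There is a compact, purely unrectifiable subset of $\He^1$, of finite
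$\Hm^3$ measure, all of whose vertical projections have area at least $1/2$
(Corollary~\ref{c:all}).
\end{enumerate}
\end{theorem}

Item~\ref{i:big} concerns the quantitative theory. Chousionis, F\"assler and
Orponen \cite{CFO} proved that a $3$-Ahlfors regular subset of $\He^1$ has big
pieces of intrinsic Lipschitz graphs if it has big vertical projections and
satisfies a weak geometric lemma. In $\R^n$, Orponen \cite{Or} showed that the
second hypothesis can be dropped when the projections are big for a ball of
directions. This is impossible in $\He^1$: intrinsic Lipschitz graphs are
rectifiable \cite{FSSC3}, so our set meets each of them in measure zero.
Item~\ref{i:true} suggests asking whether Orponen's theorem survives for $k<n$.
We do not address that question.

\subsection{Description and structure of the article}

Section~\ref{s:basic} fixes the notation. The effect of vertical projections on
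Hausdorff dimension has been studied since \cite{BDFMT,BFMT}. In $\He^1$, sets of
dimension $3$ have almost all projections of dimension $3$ \cite{FO}, and sets of
larger dimension have almost all projections of positive area \cite{Ha}. These
results do not decide what happens to sets of finite $\Hm^3$ measure. Hovila
\cite{Ho} proved a Besicovitch--Federer theorem for projections \emph{onto}
isotropic subspaces, with Euclidean rectifiability. Intrinsic rectifiability was
characterized by tangent subgroups, under a lower density assumption, in
\cite{MSSC}. See \cite{Ma2} for a survey.

Our method has two points of contact with Kozhevnikov's study \cite{Ko} of the level sets of maps
$\He^1\to\R^2$, which he calls vertical curves. The
first, which we take from it, is to recognize compact subsets of level sets by a \emph{Whitney condition}
on pairs of points (Theorem~\ref{t:whitney}). The second is that the vertical
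separation of two points is an increment of height corrected by an area. The two
terms are comparable for horizontal oscillations of amplitude $R$ and vertical
period $R^2$. By a lacunary superposition of oscillations near this critical
scaling, Kozhevnikov makes the area cancel the height, and obtains a vertical
curve of measure zero. For later work on vertical curves see \cite{AY1,AY2}.

Section~\ref{s:regular} treats $k<n$. The cosets of a horizontal subgroup of
dimension $k+1$ are Euclidean spaces, and the classical theorem applies in them.
Reduction to one-dimensional slices is also the idea of White's proof \cite{Wh}
of Federer's theorem. It gives fragments of horizontal curves in $E$ in $2n-k$
independent directions. We then join nearby points of a large subset of $E$ by
boundedly many short steps along these fragments (Lemma~\ref{l:chains}). The
first stage of this argument follows the proof that approximate partial
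derivatives give approximate differentiability; compare \cite{BV}. The chains
yield the Whitney condition.

Section~\ref{s:irregular} treats $k=n$. A similar cancellation of height and
area occurs for a \emph{pair} of vertical curves. It produces two curves, at distance
$R$, which meet the same horizontal lines (Lemma~\ref{l:conj}). In the language
of classical projective geometry, they are conjugate lines of a linear line
complex. Related ruled configurations are used in \cite{CK,KZ}. We cut a piece of
vertical plane into strips of height $R^2$ and replace every second strip by its
conjugate. This destroys flatness at scale $R$ and loses almost nothing in any
projection. We repeat the operation along a lacunary sequence of scales.

The Euclidean results that we use are stated in Appendix~\ref{s:app}.

\section{Basic notions and notation}\label{s:basic}

\subsection{Heisenberg groups}

Write $\zeta=(x,y)\in\R^n\times\R^n$ and
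$\omega(\zeta,\zeta')=x\cdot y'-y\cdot x'$. The group $\He^n$ is
$\R^{2n}\times\R$ with the law
\[
 (\zeta,z)(\zeta',z')=\big(\zeta+\zeta',\ z+z'+\tfrac12\omega(\zeta,\zeta')\big).
\]
We put $\pi(\zeta,z)=\zeta$ and $\delta_r(\zeta,z)=(r\zeta,r^2z)$, and identify
$\zeta$ with $(\zeta,0)$. The distance is $d(p,q)=\|p^{-1}q\|$, where
$\|(\zeta,z)\|=\max\{|\zeta|,|z|^{1/2}\}$. Balls are closed. Hausdorff measures
are defined from $d$, without normalizing constants, and $|A|$ is the Lebesgue
measure of $A$. A compact set $E$ is \emph{$m$-Ahlfors regular} if
$\Hm^m(E\cap B(p,r))$ is comparable to $r^m$ for $p\in E$ and $0<r\le1$.

\paragraph{Horizontal subgroups.}
Let $\I_k$ be the set of $k$-dimensional subspaces $V\subset\R^{2n}$ on which
$\omega$ vanishes. Each is an abelian subgroup of $\He^n$, and $d$ is Euclidean on
its left cosets. Put
\[
 V^\omega=\{\zeta:\omega(\zeta,v)=0\text{ for all }v\in V\},
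 \qquad V^\natural=V^\omega\cap V^\perp .
\]
Then $V^\omega=V\oplus V^\natural$, the space $V^\natural$ has dimension
$2(n-k)$, and $\omega$ is nondegenerate on it. Elements of $V^\omega$ commute with
those of $V$.

The unitary group acts transitively on $\I_k$. For $k<n$ it also acts transitively
on the \emph{flags} $(V,U)$, where $V\in\I_k$, $U\in\I_{k+1}$ and $V\subset U$.
``Almost every'' refers to the invariant probability measures. Given $U$, the
space $V$ is a uniformly distributed hyperplane of $U$. Given $V$, we have
$U=V+\R e$ with $e$ uniform on the unit sphere of $V^\natural$.

\paragraph{Vertical projections.}
Let $W_V=V^\perp\times\R$. The map $(w,v)\mapsto wv$ is a diffeomorphism
$W_V\times V\to\He^n$ which preserves Lebesgue measure. We define $\Pi_V(wv)=w$.
For $p=w_0v_0$, the map $w\mapsto\Pi_V(pw)=w_0v_0wv_0^{-1}$ has Jacobian one.
Hence
\begin{equation}\label{e:scaling}
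 |\Pi_V(p\,\delta_rA)|=r^{2n+2-\dim V}\,|\Pi_V(A)| .
\end{equation}
A set $A$ is \emph{$V$-negligible} if $|\Pi_V(A)|=0$, that is, if $AV$ is a null
set in $\He^n$.

\begin{lemma}[slices]\label{l:slices}
Let $U\in\I_j$, where $k\le j\le n$. For every $A\subset\He^n$,
\[
 \int^*_{W_U}\Hm^{j-k}(A\cap wU)\,dw\le C\,\Hm^m(A).
\]
In particular $|\Pi_V(A)|\le C\Hm^m(A)$ for $V\in\I_k$.
\end{lemma}

\begin{proof}
Cover $A$ by balls $B_i$ of radii $r_i\le\varepsilon$. Then
\[
 \Hm^{j-k}_{2\varepsilon}(A\cap wU)\le\sum_i(2r_i)^{j-k}\mathbf 1_{\Pi_U(B_i)}(w).
\]
By \eqref{e:scaling}, the right side has integral $C\sum r_i^m$. Take nearly
optimal covers, let $\varepsilon\to0$ and apply Fatou's lemma.
\end{proof}

\subsection{Rectifiability}

A map $F$ from an open subset of $\He^n$ to $\R^k$ is of class $C^1_H$ if
\[
 F(q)=F(p)+d_hF(p)\,\pi(p^{-1}q)+o(d(p,q))\qquad(q\to p),
\]
with linear maps $d_hF(p):\R^{2n}\to\R^k$ that depend continuously on $p$.

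\begin{Def}
A \emph{regular submanifold} of codimension $k$ is a set which is locally the zero
set of such a map, with $d_hF$ surjective. A set $E$ is \emph{purely
unrectifiable} if $\Hm^m(E\cap\Sigma)=0$ for every regular submanifold $\Sigma$ of
codimension $k$.
\end{Def}

\paragraph{The Whitney condition.}
The next statement is the Whitney extension theorem of \cite{FSSC1}, applied to
each component with zero prescribed values.

\begin{theorem}\label{t:whitney}
Let $K\subset\He^n$ be compact. Let $L(p):\R^{2n}\to\R^k$ be surjective linear
maps, continuous in $p\in K$, such that
\begin{equation}\label{e:whitney}
 |L(p)\,\pi(p^{-1}q)|=o(d(p,q))\quad\text{uniformly for }p,q\in K.
\end{equation}
Then there is $F\in C^1_H(\He^n,\R^k)$ with $F=0$ and $d_hF=L$ on $K$. In
particular, $K$ lies in a regular submanifold of codimension $k$.
\end{theorem}

\paragraph{Projections of regular submanifolds.}
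We use the following consequence of the implicit function theorem and the area
formula of \cite{FSSC2}. If $p\in\Sigma=F^{-1}(0)$ and $d_hF(p)$ is injective on
$V\in\I_k$, then $\Hm^m(A)$ and $|\Pi_V(A)|$ are comparable for all Borel sets
$A\subset\Sigma$ in some neighbourhood of $p$. This gives the known half of the
projection theorem.

\begin{proposition}\label{p:easy}
If a Borel set $E$ is not purely unrectifiable, then $|\Pi_V(E)|>0$ for almost
every $V\in\I_k$.
\end{proposition}

\begin{proof}
Choose $\Sigma$ and $p\in\Sigma$ such that $E\cap\Sigma$ has positive measure in
every neighbourhood of $p$. It suffices to show that a given subspace $T$ of
codimension $k$, here $\ker d_hF(p)$, meets almost every $V$ only at $0$.

Fix $V_0\in\I_k$. The unitary group is transitive on the unit sphere. So the
pairs $(g,v)$ with $g\in U(n)$, $v\in V_0$, $|v|=1$ and $gv\in T$ form a manifold
of dimension $\dim U(n)-1$. Its image in $U(n)$ is null.
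\end{proof}

\section{The regular case: codimension $k<n$}\label{s:regular}

In this section $k<n$. Until Theorem~\ref{t:regular}, $E$ is a compact set with
$\Hm^m(E)<\infty$.

\subsection{Horizontal slices}

For $U\in\I_{k+1}$, let $E_U$ be the set of $p\in E$ such that $E\cap pU$ has
finite length and has density one at $p$ (see Appendix~\ref{s:app}).

\begin{Def}
A flag $(V,U)$ is \emph{good} if $E\setminus E_U$ is $V$-negligible. A subspace
$V\in\I_k$ is \emph{admissible} if $(V,V+\R e)$ is good for almost every unit
vector $e\in V^\natural$.
\end{Def}

\begin{lemma}\label{l:flags}
Almost every flag is good. Consequently, for almost every $U\in\I_{k+1}$, almost
every hyperplane of $U$ is admissible.
\end{lemma}

\begin{proof}
We first check measurability. The compact set $\{u\in U:|u|\le r,\ pu\in E\}$
depends upper semicontinuously on $(U,p,r)$. The same is true of its
$\Hm^1_\varepsilon$ content, computed with open covers. Its length is therefore a
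Borel function of $(U,p,r)$, and $\{(U,p):p\in E_U\}$ is a Borel set. Hence
\[
 \mathcal B=\{(V,U,q):q\in(E\setminus E_U)V\}
\]
is analytic, and Fubini's theorem applies to it and to its sections.

Fix $U$. By Lemma~\ref{l:slices}, almost every coset $wU$ meets $E$ in a set of
finite length. For such a coset, $(E\setminus E_U)\cap wU$ is purely
$1$-unrectifiable in the Euclidean sense (Theorem~\ref{t:density}). By
Theorem~\ref{t:BF}, its saturation by $V$ is null in $wU$ for almost every
hyperplane $V\subset U$. Thus $\mathcal B$ is null, so almost every flag is good.
It follows that almost every $V\in\I_k$ is admissible, which gives the second
assertion.
\end{proof}

\begin{Def}\label{d:diff}
Let $V\in\I_k$ and let $e\in V^\natural$ be a unit vector. A compact set $K$ is
\emph{$(V,e)$-differentiable} if there are a continuous map $\tau:K\to e+V$ and a
bounded function $\eta$, with $\eta(t)\to0$ as $t\to0$, such that
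\begin{equation}\label{e:diff}
 p,q\in K,\quad p^{-1}q\in te+V
 \quad\Longrightarrow\quad
 |\pi(p^{-1}q)-t\,\tau(p)|\le|t|\,\eta(t).
\end{equation}
\end{Def}

This property passes to compact subsets. For $p,q$ as in \eqref{e:diff} we have
$d(p,q)\le C|t|$. In particular, $K$ meets each coset of $V$ at most once.

\begin{lemma}\label{l:pieces}
If $(V,V+\R e)$ is good, then $E$ is the union of a $V$-negligible set and
countably many $(V,e)$-differentiable compact sets.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:slices}, almost every coset of $V$ meets $E$ in a finite set. So,
up to a negligible set, $E$ is the union of the Borel sets
\[
 \{p\in E: pv\notin E\text{ for all }v\in V\text{ with }0<|v|\le1/l\},
 \qquad l\ge1.
\]
Cut the $l$-th set into Borel pieces of diameter less than $1/l$. The map $\Pi_V$
is injective on each piece. By Lusin's theorem it is enough to treat a subset of
$E$ of the form $\{w\varphi(w):w\in A\}$, where $A\subset W_V$ is compact and
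$\varphi:A\to V$ is continuous. Write $w_t=w\cdot(te)\in W_V$. Since $e$ commutes
with $V$,
\begin{equation}\label{e:graph}
 (w\varphi(w))^{-1}\,w_t\varphi(w_t)=te+\varphi(w_t)-\varphi(w).
\end{equation}

Consider the lines $t\mapsto w_t$. The flag is good, so on almost every line the
graph $\{te+\varphi(w_t):w_t\in A\}$ is covered by countably many $C^1$ arcs, after
a null set of values of $t$ is removed (Theorem~\ref{t:density}). On each arc the
critical values of the coordinate $t$ form a null set. The noncritical part is a
countable union of graphs of Lipschitz functions of $t$. Thus almost every $t$
with $w_t\in A$ is a density point of a closed set on which
$t\mapsto\varphi(w_t)$ is Lipschitz.

Let $A_l$ be the Borel set of $w\in A$ such that, for all $0<r\le1/l$, the
condition
\[
 w_s\in A\quad\text{and}\quad|\varphi(w_s)-\varphi(w)|\le l|s|
\]
fails on a subset of $[-r,r]$ of measure at most $r/4$. We have shown that the
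sets $A_l$ cover almost all of $A$. Suppose that $w,w_t\in A_l$ and
$0<|t|\le1/l$. Some point between them satisfies the condition with respect to
both, so $|\varphi(w_t)-\varphi(w)|\le l|t|$. Hence almost all of $A$ is covered by
countably many compact sets on which $\varphi$ is uniformly Lipschitz along the
lines.

On such a set, the derivative $\psi(w)$ of $\varphi$ along the line, taken relative
to the set, exists almost everywhere. By the theorems of Lusin and Egorov, we can
exhaust the set, up to measure zero, by compact subsets on which $\psi$ is
continuous and the difference quotients converge uniformly. By \eqref{e:graph},
the graphs over these subsets satisfy \eqref{e:diff} with $\tau=e+\psi$.
\end{proof}

\paragraph{A reference measure.}
We shall use several projections at once, so we need one measure which ignores
the negligible sets of all of them.

\begin{lemma}\label{l:lambda}
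Suppose that $|\Pi_V(E)|>0$ for a set of $V\in\I_k$ of positive measure. Then there
are $U\in\I_{k+1}$, admissible hyperplanes $V_0,\dots,V_k\subset U$ with
$V_0\cap\dots\cap V_k=\{0\}$, and a nonzero Radon measure $\lambda\le C\Hm^m$ on
$E$, such that every $V_j$-negligible set is $\lambda$-null for $0\le j\le k$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:flags} there is a good flag $(V_*,U)$ such that
$|\Pi_{V_*}(E)|>0$ and almost every hyperplane of $U$ is admissible. Write
$U=V_*+\R e_*$ with a unit vector $e_*\in V_*^\natural$. Lemma~\ref{l:pieces}
gives a $(V_*,e_*)$-differentiable compact set $K_*\subset E$ with
$|\Pi_{V_*}(K_*)|>0$. Let $\tau_*:K_*\to U\setminus\{0\}$ be its field. Put
\[
 \lambda(A)=|\Pi_{V_*}(A\cap K_*)| .
\]
This is a Radon measure because $\Pi_{V_*}$ is injective on $K_*$.
Lemma~\ref{l:slices} gives $\lambda\le C\Hm^m$.

By Fubini's theorem, $\lambda\{\tau_*\in V\}=0$ for almost every hyperplane
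$V=\ker\ell$ of $U$. Fix such a $V$, and let $A\subset K_*$ be $V$-negligible. We
may assume that $A$ is Borel. Each slice $K_*\cap wU$, $w\in W_U$, is a Lipschitz
graph $t\mapsto w\gamma(t)$ over a compact subset of $\R$, with
$\gamma(t)\in te_*+V_*$ and $\gamma'=\tau_*$. In these coordinates
$d\lambda=dt\,dw$. For almost every $w$, the Lipschitz function $\ell\circ\gamma$
has nonzero derivative almost everywhere, and it maps $\{t:w\gamma(t)\in A\}$ to a
null set. By the one-dimensional area formula, this set of parameters is null.
So $\lambda(A)=0$.

Almost every $(k+1)$-tuple of hyperplanes of $U$ now has the required properties.
\end{proof}

\subsection{Density along broken horizontal lines}

\begin{lemma}\label{l:words}
Let $V\in\I_k$, let $u_1,\dots,u_M\in V^\omega$, and let $K$ be compact. For
$p\in\He^n$ put
\[
 D(p,r)=\{t\in[-r,r]^M:\ p\,(t_1u_1)\cdots(t_lu_l)\in KV\text{ for }1\le l\le M\}.
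\]
Then $|D(p,r)|/(2r)^M\to1$ as $r\to0$, for all $p\in K$ outside a $V$-negligible
set.
\end{lemma}

\begin{proof}
The operator
$\mathcal M_uf(p)=\sup_r\frac1{2r}\int_{-r}^r|f(p\,(tu))|\,dt$ is bounded on
$L^2(\He^n)$, by the Hardy--Littlewood theorem on each line. The average of
$|f(p\,(t_1u_1)\cdots(t_lu_l))|$ over $[-r,r]^l$ is at most
$\mathcal M_{u_1}\cdots\mathcal M_{u_l}f(p)$. For continuous $f$, the
corresponding averages of $f$ tend to $f(p)$. By the maximal inequality they do so
almost everywhere for every $f\in L^2_{\rm loc}$.

Take $f=\mathbf 1_{KV}$ and $l=1,\dots,M$. The stated limit then holds at almost
every point of $KV$. Since $V$ commutes with the $u_i$, we have $D(pv,r)=D(p,r)$
for $v\in V$. The exceptional null set is thus a union of cosets of $V$, so it is
$V$-negligible.
\end{proof}

\subsection{Chains and the Whitney condition}

Assume the hypothesis of Lemma~\ref{l:lambda}, keep its notation, and write
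$V=V_0$.

\paragraph{Choice of directions.}
Consider the homomorphism to the dual space of $V$,
\[
 Y:\He^n\to V^*,\qquad Y(p)=\omega(\pi(p),\cdot)|_V .
\]
Its kernel is $V^\omega\times\R$, which contains $U$.

Since $V$ is admissible, $V^\natural$ has a basis of unit vectors
$e_1,\dots,e_{2(n-k)}$ such that all the flags $(V,V+\R e_i)$ are good. For
$1\le j\le k$ we have $V_j\ne V$, so $V_j^\omega\not\subset V^\omega$. As
$V_j\subset V^\omega$, the map $Y$ does not vanish on $V_j^\natural$. We can
therefore choose a unit vector $f_j\in V_j^\natural$ such that $Y(f_j)\ne0$ and
$(V_j,V_j+\R f_j)$ is good. The linear form $Y(f_j)$ has kernel $V\cap V_j$. These
kernels have trivial intersection, so $Y(f_1),\dots,Y(f_k)$ is a basis of $V^*$.

By Lemmas~\ref{l:pieces} and~\ref{l:lambda}, there is a compact set $K\subset E$
with $\lambda(K)>0$ which is $(V,e_i)$-differentiable for all $i$ and
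$(V_j,f_j)$-differentiable for all $j$. Let $\tau_i(p)\in e_i+V$ and
$\sigma_j(p)\in f_j+V_j$ be the corresponding fields, and let $T(p)$ be the span of
these $2n-k$ vectors. Then
\begin{equation}\label{e:split}
 \R^{2n}=T(p)\oplus V .
\end{equation}
Indeed, suppose that $\sum a_i\tau_i(p)+\sum b_j\sigma_j(p)\in V$. Applying $Y$
gives $b_j=0$ for all $j$. Reducing modulo $V$ then gives $a_i=0$ for all $i$.

A \emph{step of size $|t|$} is a pair $p,q\in K$ such that $p^{-1}q$ belongs to one
of the sets $te_i+V$ or $tf_j+V_j$. The reverse of a step is a step of the same
size. The two points of a step are at distance at most $C|t|$.

\begin{lemma}[chains]\label{l:chains}
For $0\le j\le k$ there are a compact set $K_j\subset K$ with $\lambda(K_j)>0$ and a
constant $C_j$ with the following property. Suppose that $p,q\in K_j$,
$d(p,q)\le1/C_j$, and
\[
 Y(q)-Y(p)\in\spn\{Y(f_1),\dots,Y(f_j)\}.
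\]
Then $p$ and $q$ are joined in $K$ by at most $C_j$ steps, each of size at most
$C_j\,d(p,q)$.
\end{lemma}

\begin{proof}
\textbf{The case $j=0$.} Let $G=V^\natural\times\R$, a subgroup isomorphic to
$\He^{n-k}$. Since $k<n$, there are indices $a,b$ with $\omega(e_a,e_b)\ne0$. Let
$u_1,\dots,u_M$ be the list $e_1,\dots,e_{2(n-k)},e_a,e_b,e_a,e_b$, and put
\[
 g(t)=(t_1u_1)\cdots(t_Mu_M).
\]
The polynomial map $g:\R^M\to G$ is onto, because the last four factors can produce
any central element. By Sard's theorem it is a submersion at some point, and hence
almost everywhere. So the image $\kappa_r$ under $g$ of the uniform probability
measure on $[-r,r]^M$ is absolutely continuous on $G$. Translation is continuous
in $L^1(G)$, and $g(rt)=\delta_rg(t)$. Hence there is $\varepsilon>0$ such that, for
all Borel sets $A\subset G$ and all $h\in G$,
\begin{equation}\label{e:tv}
 \|h\|\le\varepsilon r\quad\Longrightarrow\quad|\kappa_r(hA)-\kappa_r(A)|\le\tfrac14 .
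\end{equation}

Apply Lemma~\ref{l:words}, and then Egorov's theorem for $\lambda$. We obtain
$r_0>0$ and a compact set $K_0\subset K$ with $\lambda(K_0)>0$ such that
$|D(p,r)|\ge\frac34(2r)^M$ for $p\in K_0$ and $r\le r_0$.

Let $p,q\in K_0$ be distinct, with $Y(p)=Y(q)$ and
$r:=d(p,q)/\varepsilon\le r_0$. Then $p^{-1}q=hv$ with $h\in G$, $v\in V$ and
$\|h\|\le\varepsilon r$. The compact sets $g(D(p,r))$ and $g(D(q,r))$ have
$\kappa_r$-measure at least $3/4$. By \eqref{e:tv}, the first meets the left
translate of the second by $h$. So there are $t\in D(p,r)$ and $t'\in D(q,r)$ with
\[
 p\,g(t)V=q\,g(t')V .
\]
Each coset $p\,(t_1u_1)\cdots(t_lu_l)V$, $0\le l\le M$, contains exactly one point
of $K$. Consecutive points form steps of size at most $r$. The same holds for $q$
and $t'$, and the two chains end at the same point.

\textbf{From $j-1$ to $j$.} Apply Lemma~\ref{l:words} to $V_j$, the single vector
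$f_j$, and the set $K_{j-1}$. Its exceptional set is $\lambda$-null. By Egorov's
theorem there are $r_j>0$ and a compact set $K_j\subset K_{j-1}$ with
$\lambda(K_j)>0$ such that, for $p\in K_j$ and $r\le r_j$, the set
\[
 I_p=\{s\in\R:p\,(sf_j)\in K_{j-1}V_j\}
\]
satisfies $|[-r,r]\setminus I_p|\le r/4$.

Let $p,q\in K_j$ be as in the statement and close enough. Let $\alpha$ be the
coefficient of $Y(f_j)$ in $Y(q)-Y(p)$, so that $|\alpha|\le Cd(p,q)$. If
$\alpha=0$, the induction hypothesis applies directly. Otherwise there is $s$
between $0$ and $\alpha$ with $s\in I_p$ and $s-\alpha\in I_q$. Take
\[
 p'\in K_{j-1}\cap p\,(sf_j)V_j,\qquad
 q'\in K_{j-1}\cap q\,((s-\alpha)f_j)V_j .
\]
The pairs $p,p'$ and $q,q'$ are steps of size at most $|\alpha|$, so
$d(p',q')\le Cd(p,q)$. Since $Y$ vanishes on $V_j$,
\[
 Y(q')-Y(p')=Y(q)-Y(p)-\alpha Y(f_j).
\]
The induction hypothesis therefore applies to $p'$ and $q'$.
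\end{proof}

\begin{theorem}[projection theorem]\label{t:regular}
Let $k<n$, and let $E\subset\He^n$ be a purely unrectifiable Borel set with
$\Hm^m(E)<\infty$. Then $|\Pi_V(E)|=0$ for almost every $V\in\I_k$.
\end{theorem}

\begin{proof}
The set $E$ is a countable union of compact sets and an $\Hm^m$-null set. By
Lemma~\ref{l:slices} we may assume that $E$ is compact. Suppose that the
conclusion fails, and take the set $K_k$ of Lemma~\ref{l:chains}.

For $j=k$ the condition on $Y$ is void. So any two nearby points $p,q\in K_k$ are
joined by boundedly many steps of size $O(d(p,q))$, all within distance
$O(d(p,q))$ of $p$. The map $\pi$ is a homomorphism, so $\pi(p^{-1}q)$ is the sum
of the horizontal increments of these steps. By \eqref{e:diff} and the uniform
continuity of the fields $\tau_i,\sigma_j$ on $K$,
\[
 \dist\big(\pi(p^{-1}q),T(p)\big)=o(d(p,q))\quad\text{uniformly for }p,q\in K_k .
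\]
Let $L(p):\R^{2n}\to V\cong\R^k$ be the projection with kernel $T(p)$, given by
\eqref{e:split}. It is continuous in $p$ and satisfies \eqref{e:whitney}. By
Theorem~\ref{t:whitney}, $K_k$ lies in a regular submanifold. But
$\Hm^m(K_k)\ge\lambda(K_k)/C>0$, a contradiction.
\end{proof}

\section{Irregular examples: codimension $k=n$}\label{s:irregular}

Until Subsection~\ref{ss:higher} we work in $\He^1$, and $C$ denotes absolute
constants.

\subsection{Conjugate vertical curves}

We use the coordinates
\[
 [x;y,t]=(x,0,0)(0,y,t)=(x,\,y,\,t+xy/2).
\]
A \emph{sheet} is a plane $\{x=\text{const}\}$. On a sheet the distance is
$\max\{|y-y'|,|t-t'|^{1/2}\}$, and \emph{area} means $dy\,dt$. The group law reads
\begin{equation}\label{e:law}
 [x_0;y_0,t_0]\,[x;y,t]=[x_0+x;\ y_0+y,\ t_0+t-xy_0].
\end{equation}

On the sheet $\{x=0\}$, the projection $\Pi_\theta$ has the form
$(y,t)\mapsto(y\cos\theta,\ t+c_\theta y^2)$. With \eqref{e:scaling}, this gives,
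for a Borel subset $A$ of any sheet,
\begin{equation}\label{e:cos}
 |\Pi_\theta(A)|=|\cos\theta|\,\operatorname{area}(A).
\end{equation}
We regard $|\Pi_\theta(A)|$ as the measure of the set of horizontal lines of
direction $\theta$ which meet $A$.

\begin{lemma}\label{l:conj}
Let $R>0$. The points $[x;y,t]$ and $[x+R;y',t']$ lie on a common horizontal line
if and only if
\begin{equation}\label{e:conj}
 t-Ry/2=t'+Ry'/2 .
\end{equation}
\end{lemma}

\begin{proof}
Two points $p,q$ lie on a horizontal line exactly when $p^{-1}q$ has zero last
coordinate. Here
\[
 [x;y,t]^{-1}[x+R;y',t']=(0,-y,-t)(R,0,0)(0,y',t')
 =\big(R,\ y'-y,\ t'-t+R(y+y')/2\big).\qedhere
\]
\end{proof}

\begin{remark}
The \emph{vertical lift} of a planar path, in the sense of \cite{Ko}, is the curve
whose height is the parameter plus the swept area. The curves
\[
 \Gamma_u(s)=[x;\,2s/R,\,u+s],\qquad\Gamma'_u(s)=[x+R;\,-2s/R,\,u+s]
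\]
are vertical lifts of two parallel lines, run in opposite senses with speed $2/R$.
In the last coordinate of $\Gamma_u(s)^{-1}\Gamma'_{u'}(s')$, the area term cancels
$s'-s$ and leaves $u'-u$. Thus a horizontal line transverse to the sheets meets
$\Gamma_u$ if and only if it meets $\Gamma'_u$, \emph{whatever its direction}.
\end{remark}

\subsection{Splitting a square}

Let $\square=[-\frac12,\frac12]^2$ and $Q=\{[0;y,t]:(y,t)\in\square\}$. A
\emph{tile} of side $r$ and centre $c$ is a set $c\,\delta_r(Q)$. It is an
$r\times r^2$ rectangle in a sheet, of area $r^3$.

Fix an even integer $N\ge200$, and put $R=1/N$ and $\rho=R^2$. For $i,l\in\Z$
define the \emph{cells}
\[
 P^\pm_{i,l}=\{(y,t):\ iR^2\le t\le(i+1)R^2,\quad lR^2\le t\pm Ry/2\le(l+1)R^2\}.
\]
A cell is a parallelogram. Its sections at constant $t$ have length $2R$, and its
total extent in $y$ is $4R$. We \emph{select}
\begin{itemize}
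\item in the sheet $\{x=0\}$, the cells $P^-_{i,l}\subset\square$ with $l$ even;
\item in the sheet $\{x=R\}$, the cells $P^+_{i,l}\subset\square$ with $l$ odd.
\end{itemize}
The grid $\rho\Z\times\rho^2\Z$ cuts both sheets into tiles of side $\rho$. Those
contained in a selected cell are the \emph{$N$-children} of $Q$. Their centres lie
in $B(0,1)$. A child with centre $[x;y,t]$ is \emph{inner} if $|t|\le\frac12-R$.

\begin{lemma}\label{l:split}
The $N$-children have the following properties.
\begin{enumerate}
\item[(a)] Their total area is at most $1$. That of the children which are not
inner is at most $6R$.
\item[(b)] For every $\theta$, the horizontal lines of direction $\theta$ which meet
$Q$ and meet no child have measure at most $13R$.
\item[(c)] Let $c$ be the centre of a child and let $\rho\le s\le1$. The children
in the same sheet with centres in $B(c,Cs)$ have total area at least $s^3/C$.
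\item[(d)] Let $c$ be the centre of an inner child. There are children with centres
$c',c''\in B(c,CR)$ such that
\[
 \pi(c^{-1}c')=R\,(0,a'),\quad|a'|\ge1/3,\qquad\pi(c^{-1}c'')=R\,(\pm1,a'').
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The reflection $y\mapsto-y$ takes the selected cells $P^+_{i,l}$ to cells
$P^-_{i,l}\subset\square$ which are not selected. This gives the first bound. The
children which are not inner lie in four strips of width $1$ and height
$R+\rho^2$.

(b) By \eqref{e:cos} we may assume that $\cos\theta\ne0$. Put $\beta=\tan\theta$. By
Lemma~\ref{l:conj}, the line through $[0;y,t]\in Q$ meets the other sheet at
$[R;y',t']$, where
\[
 y'=y+\beta R,\qquad u:=t-Ry/2=t'+Ry'/2 .
\]
Suppose that
\begin{equation}\label{e:safe}
 |y|\le\tfrac12-(4+|\beta|)R,\qquad|t|\le\tfrac12-\tfrac R2,\qquad
 \dist(u,R^2\Z)>R^3 .
\end{equation}
Then $(y,t)$ and $(y',t')$ belong to $\square$, and $|y|,|y'|\le\frac12-4R$. For each
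of the two points choose a grid rectangle in $\square$ which contains it. On a grid
rectangle, $t$ stays between consecutive multiples of $R^2$, and $t\pm Ry/2$ varies
by at most $R^4+R^3/2\le R^3$. So the two rectangles lie in cells $P^-_{i,l}$ and
$P^+_{i',l}$ with the \emph{same} index $l=\lfloor u/R^2\rfloor$. Both cells are
contained in $\square$, because $\frac12\in R^2\Z$. One of them is selected, and so
the line meets a child.

The part of $\square$ where \eqref{e:safe} fails has area at most
$(8+2|\beta|)R+R+2R$. Multiplying by $|\cos\theta|$ gives at most $13R$.

(c) First let $s\le R$. A selected cell is cut by the grid into $N^2$ rows of height
$\rho^2$. In each row the children form one consecutive run. Its length is at least
$R$, and it comes within $2\rho$, in the coordinate $y$, of both slanted sides.
Changing $t$ by at most $s^2$ moves these sides by at most $2s^2/R\le2s$. Take
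$\lfloor s^2/\rho^2\rfloor$ consecutive rows of the cell, including the row of $c$.
Each contains $\lfloor s/\rho\rfloor$ children with centres in $B(c,Cs)$. Their
total area is at least $s^3/4$. In particular, the children in any selected cell
have total area at least $R^3/4$.

Now let $R\le s\le1$. For fixed $i$ the cells are consecutive translates of each
other by $2R$ in $y$, and every second one inside $\square$ is selected. Hence every
point of either copy of $\square$ has at least $(s/R)^3/C$ selected cells of its own
sheet within distance $Cs$. This proves (c). Taking $s=R$, we also see that every
such point is within $CR$ of the centre of a child in its sheet.

(d) Take for $c'$ the centre farthest from $c$ in its run. Next write $c=[x;y,t]$.
For one choice of sign, the point $c\,(\pm R,0,0)=[x\pm R;y,t\mp Ry]$ lies in the
other sheet. It lies in that copy of $\square$, since the child is inner. Take for
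$c''$ the centre of a child in that sheet within $CR$ of this point.
\end{proof}

\subsection{Lacunary iteration}

Put $r_0=1$ and, for $j\ge1$,
\[
 N_j=100\cdot2^j,\qquad d_j=r_{j-1}/N_j,\qquad r_j=r_{j-1}/N_j^2 .
\]
Generation $0$ consists of $Q$. If $c\,\delta_{r_{j-1}}(Q)$ belongs to generation
$j-1$, its children are the tiles $c\,\delta_{r_{j-1}}(S)$, where $S$ runs through
the $N_j$-children of $Q$. These tiles form generation $j$, and have side $r_j$.

The centres converge along every infinite line of descent. For a tile $S$, let
$E(S)$ be the compact set of the limits along the lines of descent through $S$. Put
$E=E(Q)$. The coordinate $x$ on $E$ is a lacunary series $\sum\epsilon_jd_j$ with
$\epsilon_j\in\{0,1\}$. The digit $\epsilon_j$ records the parity of a strip of
height $d_j^2$.

Let $S$ be a tile of generation $j$ with centre $c$. Then $E(S)\subset B(c,2r_j)$.
By Lemma~\ref{l:split}(a), its descendants of any one generation have total area at
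most $r_j^3$. Covering $E(S)$ by the corresponding balls gives
\begin{equation}\label{e:mass}
 \Hm^3(E(S))\le64\,r_j^3 .
\end{equation}

\begin{lemma}\label{l:sheets}
The sheets which contain tiles of generation $j\ge1$ are at least $d_j$ apart. In
each sheet, the tiles of generation $j$ have disjoint interiors.
\end{lemma}

\begin{proof}
These sheets are among those with $x=\sum_{i\le j}\epsilon_id_i$. Since
$d_{i+1}\le d_i/2$, different sequences of digits give values at least $d_j$ apart.
So the tiles in one sheet have the same digit $\epsilon_j$, and their parents lie in
one sheet.

By \eqref{e:law}, the children with digit $\epsilon_j$ of a parent centred at
$[x_0;y_0,t_0]$ lie in the $(y,t)$-rectangle of the parent, shifted in $t$ by
$-\epsilon_jd_jy_0$. The $y$-intervals of all the parents belong to one grid,
because the $N_i$ are even. Parents in the same column receive the same shift. Thus
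the shifted rectangles have disjoint interiors, and the claim follows by induction.
\end{proof}

\begin{lemma}[persistence of projections]\label{l:persist}
For every tile $S$ of generation $j$ and every $\theta$,
\[
 |\Pi_\theta(S)\setminus\Pi_\theta(E(S))|\le0.13\cdot2^{-j}\,r_j^3 .
\]
\end{lemma}

\begin{proof}
The descendants of generation $l$ lie within $3r_l$ of the compact set $E(S)$. So if
a horizontal line meets $S$ and misses $E(S)$, there is a last generation $l\ge j$
in which it meets $S$ or a descendant. It then meets a tile of that generation and
none of its children. By Lemma~\ref{l:split}(a),(b) and \eqref{e:scaling}, the lines
of direction $\theta$ for which this happens in generation $l$ have measure at most
$13r_j^3/N_{l+1}$. Sum over $l\ge j$.
\end{proof}

\begin{proposition}\label{p:E}
The set $E$ is $3$-Ahlfors regular. We have $|\Pi_\theta(E)|\ge|\cos\theta|-0.13$ for
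all $\theta$, and $|\Pi_\theta(E)|>0$ whenever $\cos\theta\ne0$. Moreover,
\begin{equation}\label{e:big}
 |\Pi_\theta(E\cap B(p,r))|\ge r^3/C
 \qquad(p\in E,\quad0<r\le1,\quad|\theta|\le\pi/3).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{e:cos} and Lemma~\ref{l:persist},
$|\Pi_\theta(E(S))|\ge(|\cos\theta|-0.13\cdot2^{-j})r_j^3$ for every tile $S$ of
generation $j$. Taking $j=0$, and then $j$ large, gives the two assertions on
$\Pi_\theta(E)$.

Let $p\in E$ and $r_j\le s\le r_{j-1}$.

\textbf{Upper bound.} The tiles $S$ of generation $j$ for which $E(S)$ meets
$B(p,s)$ lie in $B(p,4s)$. Their parents lie in one sheet. This is clear for $j=1$.
For $j\ge2$ it follows from Lemma~\ref{l:sheets}, since $d_{j-1}\ge200r_{j-1}$. So
the tiles lie in at most two sheets. They have disjoint interiors, and hence total
area at most $Cs^3$. By \eqref{e:mass}, $\Hm^3(E\cap B(p,s))\le Cs^3$.

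\textbf{Lower bound.} Choose a tile $S$ of generation $j$ with $p\in E(S)$. Apply
Lemma~\ref{l:split}(c), rescaled, to the children of its parent. We obtain tiles $S'$
of generation $j$ in one sheet, of total area $a\ge s^3/C$, with
$E(S')\subset B(p,Cs)$. Their union has a projection of measure $a|\cos\theta|$. By
Lemma~\ref{l:persist},
\[
 |\Pi_\theta(E\cap B(p,Cs))|\ge(|\cos\theta|-0.13)\,a .
\]
Taking $s=r/C$ proves \eqref{e:big}. Lemma~\ref{l:slices} then gives
$\Hm^3(E\cap B(p,r))\ge r^3/C$.
\end{proof}

The next lemma says that the Whitney condition fails at almost every point.

\begin{lemma}\label{l:notflat}
For $\Hm^3$-almost every $p\in E$, the only linear form $\ell$ on $\R^2$ such that
\[
 \ell(\pi(p^{-1}q))=o(d(p,q))\qquad(q\in E,\ q\to p)
\]
is $\ell=0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:split}(a) and \eqref{e:mass}, the union of the sets $E(S)$, over the
tiles $S$ of generation $j$ which are not inner, has measure at most $C/N_j$. These
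numbers are summable. So for almost every $p$ and all large $j$, we have $p\in E(S)$
with $S$ an inner tile of generation $j$.

Let $S',S''$ be the tiles given by Lemma~\ref{l:split}(d), and pick $q'\in E(S')$ and
$q''\in E(S'')$. These points lie within $Cd_j$ of $p$. Since $r_j=d_j/N_j$,
\[
 \frac{\pi(p^{-1}q')}{d_j}=(0,a'_j)+O(1/N_j),\qquad
 \frac{\pi(p^{-1}q'')}{d_j}=(\pm1,a''_j)+O(1/N_j),
\]
with $|a_j'|\ge1/3$. Let $j\to\infty$. The first relation gives $\ell(0,1)=0$, and
the second then gives $\ell(1,0)=0$.
\end{proof}

\subsection{The example in $\He^n$}\label{ss:higher}

Let $n\ge1$ and $k=n$, so that $m=n+2$. Write $x=(x_1,\bar x)$ and
$y=(y_1,\bar y)$. The subgroup $\{\bar x=0\}$ is the direct product
$\He^1\times\R^{n-1}$, and its distance is comparable to the product distance. In
this subgroup put
\[
 E^n=E\times[0,1]^{n-1},\qquad E^1=E .
\]

\begin{theorem}\label{t:irregular}
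The compact set $E^n$ is $(n+2)$-Ahlfors regular and purely unrectifiable in
codimension $n$. We have $|\Pi_V(E^n)|>0$ for every $V\in\I_n$ transverse to
$\{x=0\}$, and hence for almost every $V\in\I_n$.
\end{theorem}

\begin{proof}
\textbf{Regularity.} By Proposition~\ref{p:E}, the product of $\Hm^3|_E$ and Lebesgue
measure on the cube gives balls of radius $r\le1$ centred on $E^n$ a mass comparable
to $r^{n+2}$. It is therefore comparable to $\Hm^{n+2}|_{E^n}$.

\textbf{Unrectifiability.} Suppose that $E^n$ meets a regular submanifold $\Sigma$ in
positive measure. The measure on $E^n$ is doubling. So there is a density point
$p\in\Sigma$ of $E^n\cap\Sigma$ in $E^n$ whose first component satisfies
Lemma~\ref{l:notflat}. By Ahlfors regularity, every $q\in E^n$ is within
$o(d(p,q))$ of a point of $\Sigma$. If $\Sigma=F^{-1}(0)$ near $p$, it follows that
\[
 d_hF(p)\,\pi(p^{-1}q)=o(d(p,q))\qquad(q\in E^n,\ q\to p).
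\]
Varying the first component of $q$, we see from Lemma~\ref{l:notflat} that
$d_hF(p)$ vanishes on the $(x_1,y_1)$-plane. Varying the second, we see that it
vanishes on the $\bar y$-space. Its kernel thus has dimension at least $n+1$. This
contradicts surjectivity onto $\R^n$.

\textbf{Projections.} A subspace $V$ as in the statement is a graph $\{y=Bx\}$. It
contains the vector $v$ with $x=(1,0,\dots,0)$ and $y=(\beta,\bar b)$, the first
column of $B$. For $w=(0,(y_1,\bar y),t)$, the line $s\mapsto w\,(sv)$ lies in
$\He^1\times\R^{n-1}$, where it reads
\[
 s\longmapsto\big((0,y_1,t)(s,s\beta,0),\ \bar y+s\bar b\big).
\]
By Proposition~\ref{p:E} and \eqref{e:cos}, for a set of $(y_1,t)$ of positive area,
the first component belongs to $E$ for some $s$. For each such $(y_1,t)$ and $s$, the
second component belongs to the cube for a set of $\bar y$ of measure one. By
Fubini's theorem, the compact set of $w\in\{x=0\}$ with $wV\cap E^n\ne\varnothing$ has
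positive measure. The map $(w,v)\mapsto wv$ is a diffeomorphism of $\{x=0\}\times V$
onto $\He^n$, so $E^nV$ has positive measure.

Almost every $V$ is transverse to $\{x=0\}$, by the proof of
Proposition~\ref{p:easy}.
\end{proof}

\begin{corollary}\label{c:all}
The union of $E$ and its image under the rotation $(x,y,z)\mapsto(-y,x,z)$ is compact
and purely unrectifiable, and has finite $\Hm^3$ measure. Each of its vertical
projections has area at least $1/2$.
\end{corollary}

\begin{proof}
The rotation is an isometric automorphism which shifts $\theta$ by $\pi/2$, and
$\max\{|\cos\theta|,|\sin\theta|\}-0.13>1/2$.
\end{proof}

\appendix
\section{Remarks on sets of finite length}\label{s:app}

We state the two Euclidean theorems used in Section~\ref{s:regular}. Let
$A\subset\R^N$ be a Borel set with $\Hm^1(A)<\infty$. It is \emph{$1$-rectifiable} if
countably many $C^1$ arcs cover it up to an $\Hm^1$-null set. It is \emph{purely
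$1$-unrectifiable} if it meets each such arc in an $\Hm^1$-null set. It has
\emph{density one} at $a$ if $\Hm^1(A\cap B(a,r))/(2r)\to1$ as $r\to0$.

\begin{theorem}[{\cite[Theorem 17.6]{Ma1}}]\label{t:density}
The points of $A$ at which $A$ has density one form a $1$-rectifiable set. The other
points of $A$ form a purely $1$-unrectifiable set.
\end{theorem}

\begin{theorem}[{\cite{Be,Fe}; \cite[Theorem 18.1]{Ma1}}]\label{t:BF}
If $A$ is purely $1$-unrectifiable, its orthogonal projection onto almost every line
through the origin has length zero.
\end{theorem}

\end{document}
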